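\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ex}{\operatorname{ex}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Secant Varieties in Dimension Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for large $k$, the $k$-th secant variety of a sufficiently ample embedding of any projective variety of dimension at least three is not seminormal, and is not defined as a scheme by forms of degree $k+2$. The second statement also holds for cactus varieties. Hence the conjectures of Vermeire and of Sidman and Smith are true for all $k$ exactly for curves and surfaces. They fail already for Veronese embeddings of $\P^3$, where the expected equations define the secant variety as a set.
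\end{abstract}

\maketitle

\section{Introduction}

This paper determines the dimensions in which the secant varieties of a very positive embedding behave as they do for curves. Vermeire \cite{Ve} conjectured that the ideal of $Sec^kX$ is eventually generated by forms of degree $k+2$, with Koszul relations generated by linear ones. His extension to higher dimensions of the birational transformations of Bertram and Thaddeus \cite{Be,Th} is built on such equations. We show that the conjecture fails for \emph{every} variety of dimension at least three once $k$ is large. In fact $Sec^kX$ then needs equations of degree greater than $(1+\epsilon)(k+1)$, for an absolute constant $\epsilon>0$, and it is not even seminormal (Theorem~\ref{main}).

For curves, normality and generation in degree $k+2$ were proved by Ein, Niu and Park \cite{ENP}. Choi, Lacini, Park and Sheridan \cite{CLPS} extended this to surfaces, and to $k\leq 2$ in any dimension. These are the cases in which the Hilbert scheme of $k+1$ points is smooth. Failures have been anticipated in large dimension \cite{CLPS,BBF,BK}, because the Gorenstein locus of the Hilbert scheme becomes reducible and singular. That mechanism is absent for threefolds. There the Gorenstein locus is smooth and irreducible, $Sec^kX$ is smooth off $Sec^{k-1}X$, and minors of size $k+2$ define it as a set. The obstruction we find is infinitesimal and lies along $Sec^{k-1}X$. Ercan \cite{Er} has recently shown that Haiman's conjectures also fail from dimension three on. His examples come from divisors of non-Gorenstein schemes, and our argument does not use them.

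Section~\ref{overview} recalls the conjectures and states the main theorem. In Section~\ref{boundary} we show that good behavior of the secant varieties of $\A^3$ would force a certain complex to be exact. Section~\ref{matrices} treats the analogous complex for triples of symmetric matrices. It is not exact, because three-dimensional jets of a quadric in six variables do not form a complete intersection. In Section~\ref{transfer} we carry the resulting class over to secant varieties. This is the main step. Section~\ref{global} passes from $\A^3$ to projective varieties.

\medskip
{\bf Notation:} We work over $\C$. For an irreducible variety $X\subset\P^N$, $Sec^kX$ is the closure of the union of the spans of $k+1$ points of $X$. The \emph{cactus variety} $Cac^kX$ is defined in the same way using all subschemes of length at most $k+1$. Both are reduced. We usually write $r=k+1$.

Put $R=\C[x_1,x_2,x_3]$. We regard $R^{\otimes n}$ as the polynomial functions of $n$ points $p_1,\dots,p_n\in\A^3$, and $S^nR$ as the symmetric ones. The ring $S^nR$ is generated by the power sums $\tr f=\sum_i f(p_i)$, $f\in R$. Total degree in the coordinates of points and the entries of matrices is called \emph{weight}.

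\section{Overview of the Conjectures and the Main Theorem}\label{overview}

\begin{conj}\cite[3.8]{Ve}\label{cV}
Fix $k\geq1$ and an ample line bundle $L$ on a smooth projective variety $X$. In the embedding by $L^n$, $n\gg0$, the ideal of $Sec^kX$ is generated by forms of degree $k+2$ whose Koszul relations are generated by linear syzygies.
\end{conj}

The second conjecture extends that of Eisenbud, Koh and Stillman \cite{EKS} for curves. We give it in the form stated in \cite{AP}.

\begin{conj}\cite{SS}\label{cSS}
Fix $k$, and embed a smooth projective variety $X$ by $L_1\otimes L_2$ with $L_1,L_2$ sufficiently ample. The ideal of $Cac^kX$ is generated by the minors of size $k+2$ of the catalecticant matrix $H^0(L_1)\otimes H^0(L_2)\to H^0(L_1\otimes L_2)$.
\end{conj}

\begin{thm}\cite[Theorems A, B]{CLPS}, \cite[Theorem B]{AP}\label{surfaces}
If $X$ is smooth of dimension at most two, both conjectures hold, and $Sec^kX$ is normal in every sufficiently ample embedding. \qed
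\end{thm}

We will use two facts that are special to dimension at most three.

\begin{thm}\cite{KM}, \cite[4.35]{Je}\label{gor}
The open subscheme of the Hilbert scheme of $r$ points of $\A^3$ that parametrizes Gorenstein subschemes is smooth and irreducible. \qed
\end{thm}

\begin{thm}\cite{BB}\label{sets}
If $r\leq i\leq D-r$, the minors of size $r+1$ of the $(i,D-i)$ catalecticant matrix define $Sec^{r-1}v_D(\P^3)$ as a set. \qed
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
There is a positive integer $r_0$, and for each $r>r_0$ an integer $D\geq 2r$, with the following property. Let $X$ be a projective variety of dimension at least three. Let $H$ and $L$ be very ample line bundles with $H^0(X,L\otimes H^{-D})\neq0$, and embed $X$ by $|L|$. Then:
\begin{enumerate}
\item Neither $Sec^{r-1}X$ nor $Cac^{r-1}X$ is defined as a scheme by forms of degree at most $r+r/r_0$. In particular, forms of degree $r+1$ do not suffice.
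\item $Sec^{r-1}X$ is not seminormal.
\end{enumerate}
\end{thm}

Every sufficiently ample $L$ satisfies the hypothesis. With Theorem~\ref{surfaces} this gives:

\begin{cor}
For a smooth projective variety $X$, each of the following holds for all $k$ if and only if $\dim X\leq2$: Conjecture~\ref{cV}; Conjecture~\ref{cSS}; the normality of $Sec^kX$ in sufficiently ample embeddings. \qed
\end{cor}

\begin{cor}
Let $r>r_0$. If $X$ is a smooth threefold in a sufficiently ample embedding, then $Sec^{r-1}X$ is not Cohen--Macaulay. For $D\gg0$, the scheme defined by the minors in Theorem~\ref{sets} has an embedded component.
\end{cor}

\begin{proof}
By \cite[Corollary E]{CLPS}, $Sec^{r-1}X$ is smooth off $Sec^{r-2}X$, which has codimension four. As it is not normal, it fails Serre's condition $S_2$. The scheme of minors is irreducible and is smooth off $Sec^{r-2}v_D(\P^3)$, by \cite[Theorem 1.2]{BK} and Theorem~\ref{gor}. It is not reduced, by Theorem~\ref{main}.
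\end{proof}

\begin{rem}
The proof gives no useful value of $r_0$. We do not know the least $r$ for which either conclusion of Theorem~\ref{main} holds for threefolds.
\end{rem}

\section{The Boundary Complex}\label{boundary}

It is convenient to treat all Veronese embeddings of $\A^3$ at once. Let $P=\Sym R$, and write $[f]\in P_1$ for the linear form given by $f\in R$. Let $I_r$ be the kernel and $A_r$ the image of
$$P\longrightarrow R^{\otimes r}[t_1,\dots,t_r],\qquad [f]\mapsto \sum_i t_if(p_i).$$
The ideal of $Sec^{r-1}v_D(\P^3)$ is the intersection of $I_r$ with $P^D=\Sym R_{\leq D}$. Let $B_r$ be the ring generated by $A_r$ and $S^rR$. It is graded by weight and by degree in the $t_i$. It is finitely generated, since its degree one part is a finite $S^rR$-module.

Identify $P_m$ with $S^mR$ by sending $[f]^m$ to $f(y_1)\cdots f(y_m)$. Then $(B_r)_m$ consists of the elements
\begin{equation}\label{flat}
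G^\flat=\sum_{i_1,\dots,i_m}G(p_1,\dots,p_r;p_{i_1},\dots,p_{i_m})\,t_{i_1}\cdots t_{i_m},\qquad G\in S^rR\otimes S^mR .
\end{equation}
(Thus it is the ring of invariants of a polygraph in the sense of Haiman \cite{Ha}.) Terms of (\ref{flat}) with the same monomial in $t$ are equal. Hence $G\in P_m$ lies in $I_r$ if and only if it vanishes on all $m$-tuples with at most $r$ distinct entries.

Setting $t_1=0$ gives a homomorphism of $P$-algebras
$$\partial:B_r\to R\otimes B_{r-1},\qquad \partial[f]=1\otimes[f],\quad \partial(\tr f)=f\otimes1+1\otimes\tr f.$$
The {\bf boundary complex} is
$$B_r\xrightarrow{\ \partial\ }R\otimes B_{r-1}\longrightarrow \wedge^2R\otimes B_{r-2},$$
where the second map is induced by $1\otimes\partial$. Elements of the kernel of the second map are called \emph{cocycles}. Put
$$N_r=\ker\partial,\qquad M_r=N_r\cap A_r=I_{r-1}/I_r,$$
with $I_{-1}=P$ and $M_0=N_0=\C$. So $N_r$ consists of the elements of $B_r$ divisible by $t_1\cdots t_r$. The module $M_r$ begins in degree $r$, where it is the ideal of the big diagonal in $S^rR$, multiplied by $t_1\cdots t_r$. In particular $(M_r)_r$ is stable under $S^rR$.

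\begin{prop}\label{exact}
\begin{enumerate}
\item If the $P$-module $M_c$ is generated in degree $c$ for every $c\leq r$, then $N_r=M_r$.
\item If $N_c=M_c$ for every $c<r$, then every cocycle in $R\otimes B_{r-1}$ lies in $\partial B_r$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu:S^rR\otimes S^cR\to S^{r-c}R\otimes S^cR$ be the map that identifies the $c$ points of the second factor with the last $c$ points of the first. Its image contains all power sums, so it is surjective. Suppose $M_c$ is stable under $S^cR$, and consider
\begin{equation}\label{graded}
S^rR\otimes M_c\longrightarrow I_{c-1}B_r/I_cB_r\xrightarrow{\ \partial^{r-c}\ }S^{r-c}R\otimes M_c .
\end{equation}
The first map is multiplication and is surjective. The composition is $\mu\otimes_{S^cR}M_c$, so it is surjective too.

(1) Here each $M_c$ is stable under $S^cR$, because $(M_c)_c$ is. The kernel of the composition in (\ref{graded}) is generated over $P$ by the products $aG\in S^rR\otimes S^cR$ with $a\in\ker\mu$ and $G\in(I_{c-1})_c$. Such a product maps to $(aG)^\flat$. This is zero: $G$ kills the terms of (\ref{flat}) with a repeated index, and $a$ kills the others. Hence the second map in (\ref{graded}) is injective. Applying this for $c=0,\dots,r-1$ gives $N_r\subset I_{r-1}B_r=S^rR\cdot M_r=M_r$.

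(2) Regard a nonzero cocycle $\gamma$ as a function on $\{t_1=0\}$. Let $c<r$ be least such that its restriction $\gamma_c$ to $t_1=\dots=t_{r-c}=0$ is nonzero. This restriction is symmetric in $p_2,\dots,p_{r-c}$, and hence in $p_1,\dots,p_{r-c}$ by the cocycle condition. By the minimality of $c$ it lies in $S^{r-c}R\otimes N_c$. Now $M_c=N_c$ is stable under $S^cR$, so (\ref{graded}) gives $h\in B_r$ with $\partial^{r-c}h=\gamma_c$. The cocycle $\gamma-\partial h$ is zero or has a larger value of $c$, and we repeat.
\end{proof}

The next lemma is where we use Theorem~\ref{gor}.

\begin{lemma}\label{points}
\begin{enumerate}
\item Let $T$ be a $\C$-algebra and $E$ a quotient ring of $R\otimes T$ that is free of rank $r$ over $T$. Let $\phi:E\to T$ be a linear map such that $(f,g)\mapsto\phi(fg)$ is a perfect pairing. Then there is a homomorphism $B_r\to T$ with $[f]\mapsto\phi(f)$ and $\tr f\mapsto\tr_Ef$.
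\item If $\Phi\in N_r$, then $\Phi^j\in A_r$ for all $j\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the closure of the locus of reduced subschemes in the Hilbert scheme of $r$ points of $\A^3$, with its reduced structure. Let $\mathbb V\to\mathcal H$ be the vector bundle of pairs $(Z,\phi)$ with $\phi\in H^0(\O_Z)^*$. The functions $\phi(f)$ and $\tr_Zf$ are regular on $\mathbb V$, and where $Z$ is reduced they are $[f]$ and $\tr f$. They therefore define a dominant morphism $\mathbb V\to\Spec B_r$. In (1) the fibers of $E$ are Gorenstein, so by Theorem~\ref{gor} the pair $(E,\phi)$ is a $T$-point of $\mathbb V$. This proves (1).

The Hilbert--Chow morphism is proper, and $\mathbb V$ is closed in $\mathcal H\times(R_{\leq r})^*$. Hence $\mathbb V\to\Spec B_r$ is proper, and so surjective. Let $\mathfrak d\subset B_r$ be the ideal generated by the $r\times r$ determinants $\det([f_ig_j])$. These lie in $(M_r)_r$, which is stable under $S^rR$, so $\mathfrak d\subset A_r$. By the Nullstellensatz it suffices to show that $\Phi$ vanishes at each $(Z,\phi)$ where $\mathfrak d$ does.

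At such a point the form $\phi(fg)$ on $\O_Z$ is degenerate. Its radical defines a Gorenstein subscheme $Z'\subsetneq Z$, possibly empty, through which $\phi$ factors. The cycle of $Z$ is that of $Z'$ plus at least one further point. Smooth $Z'$, using Theorem~\ref{gor}, and give the further points the coefficient $t_i=0$. This exhibits our point of $\Spec B_r$ as a limit of points where $\Phi$ vanishes.
\end{proof}

\section{Symmetric Matrices and Jets of a Quadric}\label{matrices}

Let $Q_n^\ell$ be the ring of $O(n)$-invariant polynomials in three symmetric $n\times n$ matrices $Y_1,Y_2,Y_3$ and $\ell$ vectors $w_a=(w_{ia})_i\in\C^n$. The matrices are \emph{not} required to commute. By the first fundamental theorem \cite{We}, $Q_n^\ell$ is generated by the functions $\tr u(Y)$ and $w_a^Tu(Y)w_b$, where $u$ is a word.

We denote by a bar the restriction to diagonal matrices $Y_j=\diag(x_j(p_1),\dots,x_j(p_n))$. The image $\bar Q_n^\ell\subset R^{\otimes n}[w]$ is generated by the sums $\sum_if(p_i)$ and $\sum_if(p_i)w_{ia}w_{ib}$. Restriction to $Y_j=x_j\oplus Y_j'$ and $w_a=0\oplus w_a'$ gives $\partial:Q_n^\ell\to R\otimes Q^\ell_{n-1}$, and likewise for $\bar Q^\ell_n$. Boundary complexes and cocycles are defined as before.

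\begin{prop}\label{class}
There are integers $\ell\geq n\geq2$ and a cocycle $\gamma\in R\otimes Q_{n-1}^\ell$, homogeneous in weight, such that $\bar\gamma\notin\partial\bar Q_n^\ell$.
\end{prop}

\begin{proof}
We must show that restriction to diagonal matrices is nonzero on the middle cohomology of some boundary complex.

{\bf Step 1:} {\em We may replace the $w_a$ by four vectors $\rho_1,\dots,\rho_4$ with anticommuting entries.}
Call the resulting rings $Q_n$ and $\bar Q_n$. Let $V_n^\ell\subset Q_n^\ell$ be the part that is linear in each vector. The part of $Q_n$ of degree $\ell$ in $\rho$ is $(V_n^\ell\otimes(\C^4)^{\otimes\ell}\otimes\mathrm{sgn})^{S_\ell}$. The same holds with bars, compatibly with $\partial$. This construction is exact. So if restriction is nonzero on cohomology for $Q$, it is nonzero for some $V^\ell$. Finally, the complex for $V^\ell$ is a direct summand of that for $Q^{\ell'}$ for all $\ell'\geq\ell$, with or without bars.

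{\bf Step 2:} {\em The dual of the boundary complex is a Koszul complex.}
Each weight space of $Q_n$ has finite dimension. Let $\D_n$ be the graded dual of $Q_n$, and $\bar\D_n\subset\D_n$ that of $\bar Q_n$. As $-1\in O(n)$, all invariants are even in $\rho$. The restrictions $Q_{n+n'}\to Q_n\otimes Q_{n'}$ to block diagonal matrices therefore make $\D=\bigoplus\D_n$ a commutative algebra, with subalgebra $\bar\D=\bigoplus\bar\D_n$.

We have $Q_1=\bar Q_1=R\otimes\wedge^{\rm even}\C^4$. Let $\xi_\alpha,\zeta_\alpha\in\D_1$ be the functionals that take the coefficients of $x^\alpha$ and of $x^\alpha\rho_1\rho_2\rho_3\rho_4$. The dual of the boundary complex is the degree $n$ part of the first three terms of the Koszul complex on the $\xi_\alpha$. So we need a relation $\sum e_\alpha\xi_\alpha=0$ with $e_\alpha\in\bar\D_{n-1}$ that is not a combination of Koszul relations over $\D$.

{\bf Step 3:} {\em We may replace the $\xi_\alpha$ by the $\zeta_\alpha$.}
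Take further anticommuting variables $\eta_{ia}$. The Fourier transform of $\Phi(Y,\rho)$ is the coefficient of $\prod_i\eta_{i1}\eta_{i2}\eta_{i3}\eta_{i4}$ in
$$\exp\Big(\sum_{i,a}\rho_{ia}\eta_{ia}\Big)\,\Phi(Y,\eta).$$
It sends each monomial in $\rho$ to plus or minus the complementary monomial, so it is bijective. It commutes with $O(n)$, since $\det^4=1$, and with restriction to diagonal matrices. On a product of even elements belonging to two blocks, it is the product of their transforms. Its transpose is thus an automorphism of the algebra $\D$ that preserves $\bar\D$ and sends $\xi_\alpha$ to $\zeta_\alpha$.

{\bf Step 4:} {\em We may compute in a polynomial ring.}
Let $\E$ be the polynomial ring in variables $\tau_\alpha$ ($\alpha\neq0$) and $\beta_{ab,\alpha}$ ($1\leq a<b\leq4$), where $\alpha\in\mathbb N^3$. Write $Y^\alpha=Y_1^{\alpha_1}Y_2^{\alpha_2}Y_3^{\alpha_3}$ and
$$\Omega_n=\exp\Big(\sum\tau_\alpha\tr Y^\alpha+\sum\beta_{ab,\alpha}\,\rho_a^TY^\alpha\rho_b\Big).$$
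Each weight component of $\Omega_n$ lies in $Q_n\otimes\E$, and $\Omega_{n+n'}$ restricts to $\Omega_n\otimes\Omega_{n'}$. Evaluation on the $\Omega_n$ is therefore an algebra homomorphism $\varepsilon:\D\to\E$.

For $e\in\bar\D_n$, the coefficients of $\varepsilon(e)$ are, up to factorials, the values of $e$ on the monomials in the sums $\sum_ip_i^\alpha$ ($\alpha\ne0$) and $\sum_ip_i^\alpha\rho_{ia}\rho_{ib}$. These monomials span $\bar Q_n$, so $\varepsilon$ is injective on $\bar\D_n$. The monomials of weight $d$ and degree $2j$ in $\rho$ have at most $d+j$ factors. For $n\geq d+j$ they are linearly independent, as one sees from the terms involving the largest number of distinct indices $i$. Hence each element of $\E$ lies in $\varepsilon(\bar\D_n)$ for all $n\gg0$.

It follows that a relation among the $z_\alpha=\varepsilon(\zeta_\alpha)$ in $\E$ lifts, for large $n$, to a relation among the $\zeta_\alpha$ with coefficients in $\bar\D_{n-1}$. If the lift is a combination of Koszul relations over $\D$, then so is the original relation over $\E$. It remains to show that the first Koszul homology $H_1$ of the $z_\alpha$ is nonzero.

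{\bf Step 5:} {\em The dimension count.}
With $\tau=\sum\tau_\alpha x^\alpha$ and $\beta_{ab}=\sum\beta_{ab,\alpha}x^\alpha$, we have
$$\sum z_\alpha x^\alpha=\exp(\tau)\,(\beta_{12}\beta_{34}-\beta_{13}\beta_{24}+\beta_{14}\beta_{23}).$$
Give $\tau_\alpha$ degree $|\alpha|$ and $\beta_{ab,\alpha}$ degree $|\alpha|+1$. Then $z_\alpha$ is homogeneous of degree $|\alpha|+2$. The $220$ elements $z_\alpha$ with $|\alpha|\leq9$ lie in the ideal generated by the $6\cdot35=210$ variables $\beta_{ab,\alpha}$ with $|\alpha|\leq4$. They are therefore not a regular sequence in the polynomial ring on the variables they involve. So their $H_1$ is nonzero in some degree $d_0$.

When we add an element $z$ to a finite sequence, $H_1/zH_1$ injects into the new first homology. In particular, the classes of least degree survive. Thus $H_1$ remains nonzero in some degree at most $d_0$ after we add the finitely many $z_\alpha$ of degree at most $d_0$. The other $z_\alpha$ do not affect these degrees.
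\end{proof}

\begin{rem}
With $m$ variables in place of three, the count in Step 5 succeeds for jets of high order exactly when $2^m>6$. This is why it produces nothing for surfaces.
\end{rem}

\section{From Matrices to Secant Varieties}\label{transfer}

\begin{thm}\label{key}
There is an integer $r_0$ such that $N_{r_0}\neq M_{r_0}$.
\end{thm}

Fix $n,\ell,\gamma$ as in Proposition~\ref{class}, and let $d$ be the weight of $\gamma$. We will factor restriction to diagonal matrices, up to weight $d$, through a localization of $B_r$. The factorization takes place near a functional whose Gorenstein ideal looks, in low degrees, like a free module of rank $\ell$. To construct it we use a hypersurface configuration, as in \cite{GHMN}.

\begin{lemma}\label{star}
There is a finite set $\Gamma\subset\P^2$ whose ideal in $R$ is generated by forms $u_1,\dots,u_\ell$ of the same degree $\delta$, such that the products $x^\alpha u_au_b$ with $a\leq b$ and $|\alpha|\leq d$ are linearly independent.
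\end{lemma}

\begin{proof}
Take general forms $g_1,\dots,g_\ell$ of degree $d+1$. Let $\Gamma$ be the union of the pairwise intersections of these curves, and put $u_a=\prod_{b\neq a}g_b$. A form vanishing on $\Gamma$ lies in the radical ideal $(g_\ell,u_\ell)$. Write it as $fg_\ell+f'u_\ell$. Then $f$ vanishes on the configuration given by $g_1,\dots,g_{\ell-1}$. By induction on $\ell$, the $u_a$ generate the ideal of $\Gamma$.

A relation among the products has the form $\sum_{a\leq b}h_{ab}/(g_ag_b)=0$ with $\deg h_{ab}\leq d$. The double pole along $g_a=0$ shows that $g_a$ divides $h_{aa}$, so $h_{aa}=0$. Multiplying by $g_ag_b$ and restricting to $g_a=g_b=0$ now gives $h_{ab}\in(g_a,g_b)$, so $h_{ab}=0$.
\end{proof}

Represent the points of $\Gamma$ by vectors $v\in\C^3$, and fix $e>2\delta+2d+|\Gamma|$. Define $\phi_0:R\to\C$ by $\phi_0(f)=\sum_vf_e(v)$, where $f_e$ is the component of $f$ of degree $e$. The radical $J$ of the form $\phi_0(fg)$ is a homogeneous ideal of some finite colength $s$. Forms of degree at least $|\Gamma|$ separate the points of $\Gamma$, so $J$ agrees with the ideal of $\Gamma$ in degrees at most $\delta+d$. In those degrees $J$ has as a basis the $x^\alpha u_a$ with $|\alpha|\leq d$.

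Choose a graded complement $W=\bigoplus W_i$ to $J$ in $R$, with basis $f_1,\dots,f_s$. Put $\Delta=\det([f_if_j])\in P$. Its value at $\phi_0$ is nonzero.

\begin{lemma}\label{compress}
There are homomorphisms $\kappa:Q_j^\ell\to B_{s+j}[\Delta^{-1}]$, for $j\geq0$, that commute with $\partial$.
\end{lemma}

\begin{proof}
Let $E$ be a free module of rank $s+j$ over a $\C$-algebra, with a perfect symmetric form and an action of $R$ by self-adjoint operators. Let $v\in E$ and $\phi(f)=\langle v,fv\rangle$, and suppose $\Delta(\phi)$ is a unit. The orthogonal projection onto $F=(Wv)^\perp$ is
$$\Pi=1-\sum_{i,i'}h_{ii'}\langle f_{i'}v,\,\cdot\,\rangle f_iv,$$
where $(h_{ii'})$ is the inverse of the matrix $(\phi(f_if_{i'}))$. Put
\begin{equation}\label{comp}
Y_i=\Pi x_i|_F,\qquad w_a=\Pi u_av.
\end{equation}
The $Y_i$ are self-adjoint but need not commute. (Such compressions are familiar from cubature theory; see \cite{DST}.) Expanding $\Pi$ expresses each $\tr u(Y)$ and $\langle w_a,u(Y)w_b\rangle$ as a universal polynomial in the quantities $\tr_Ef$, $\phi(f)$ and $\Delta(\phi)^{-1}$.

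Now take $E=\C^{s+j}$, with $f$ acting as $\diag(f(p_i))$ and $v=(\sqrt{t_i})_i$. Then $F$ is isometric to $\C^j$, and evaluating invariants on (\ref{comp}) defines $\kappa$. If $t_1=0$, the first basis vector is orthogonal to $Rv$. It therefore spans an orthogonal summand of $F$, on which $Y_i$ acts by $x_i(p_1)$ and in which the $w_a$ have no component. The complementary summand is the one obtained from the remaining points. So $\kappa$ commutes with $\partial$.
\end{proof}

Let $C_j$ be the quotient of $R^{\otimes j}[w]$ by the elements of weight greater than $d$. To map back to $C_j$ we add terms of low degree to $\phi_0$, an operation studied by Iarrobino \cite{Ia}.

\begin{lemma}\label{special}
For $j\leq n$ there is a homomorphism $\theta:B_{s+j}[\Delta^{-1}]\to C_j$ such that:
\begin{enumerate}
\item its image lies in the image of $\bar Q_j^\ell$;
\item it commutes with $\partial$ modulo weight greater than $d$;
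\item $\theta\kappa(\Phi)=\bar\Phi$ in $C_j$, for all $\Phi\in Q_j^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C=C_j$. Define linear maps $\lambda:J\to C^j$ and $\psi:R\to C$ by
$$\lambda(gu_a)=\big(g(p_i)w_{ia}\big)_i,\qquad \psi(gu_au_b)=\sum_ig(p_i)w_{ia}w_{ib}\qquad(\deg g\leq d).$$
We let $\lambda$ vanish in degrees above $\delta+d$. We let $\psi$ vanish on a graded complement, independent of $j$, to the span of the $gu_au_b$. Lemma~\ref{star} makes these definitions consistent. Since weights above $d$ vanish in $C$, for $f,f'\in J$ and $g\in R$ we have
$$\lambda(gf)=\diag(g(p_i))\,\lambda(f),\qquad \psi(ff')=\lambda(f)\cdot\lambda(f').$$
Put $\phi=\phi_0+\psi$ and extend scalars to $C$. Degrees below refer to the grading of $R$.

Define $\nu:R_C\to W_C$ by $\phi_0(\nu f\cdot g)=\psi(fg)$ for all $g\in W$. The map $\psi$ vanishes in degrees above $2\delta+d$, and $\phi_0$ pairs $W_i$ with $W_{e-i}$. Hence $\nu$ raises degrees by at least $e-2\delta-d>d$. On $W_C$ we have $\phi(fg)=\phi_0((1+\nu)f\cdot g)$, so $\Delta(\phi)=\Delta(\phi_0)\in\C^*$.

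For $f\in J_C$, the projection of $f$ to the $\phi$-orthogonal complement of $W_C$ is
$$f^\perp=f-\tilde f,\qquad \tilde f=(1+\nu)^{-1}\nu f\in W_C .$$
As $J$ begins in degree $\delta$, the element $\tilde f$ involves only degrees above $\delta+d$. For $f,g\in J_C$ we therefore get
$$\phi(f^\perp g^\perp)=\phi(f^\perp g)=\psi(f^\perp g)=\psi(fg)=\lambda(f)\cdot\lambda(g).$$

Let $T$ be obtained from $C$ by inverting $\det(w_{ia})_{i,a\leq j}$. This element is a nonzerodivisor, so $C\subset T$. Over $T$ the map $\lambda$ is surjective. Thus the quotient $E$ of $R_T$ by the radical of the form $\phi(fg)$ is the orthogonal sum of $W_T$ and $F=T^j$, where $f^\perp$ corresponds to $\lambda(f)$. Lemma~\ref{points}(1) gives $\theta:B_{s+j}[\Delta^{-1}]\to T$.

To compute $\theta$, order the summands of $E$ as
$$W_0,\dots,W_{\delta+d},\ F,\ W_{\delta+d+1},\dots,W_e.$$
An element $f\in J$ has image $\lambda(f)+\tilde f$ in $F\oplus W_{>\delta+d}$. If $f$ has degree $m>\delta+d$, then $\lambda(f)=0$ and $\tilde f\in W_{>m}$. Hence $R_{\geq m}$ maps into $W_{\geq m}$ for $m>\delta+d$, and each $x_i$ carries every $W_m$ into the sum of the later summands. Moreover,
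$$x_if^\perp=(x_if)^\perp+\widetilde{x_if}-x_i\tilde f\ \in\ \lambda(x_if)+W_{>\delta+d}.$$
So $x_i$ is block triangular. Its only nonzero diagonal block is $\diag(x_i(p_1),\dots,x_i(p_j))$, on $F$. Consequently
$$\theta(\tr f)=sf(0)+\sum_if(p_i),\qquad\theta([f])=\phi_0(f)+\psi(f),\qquad\theta(\Delta)\in\C^*.$$
These formulas show that $\theta$ takes values in $C$, and they give (1) and (2). Finally, apply (\ref{comp}) to $E$ with $v=1$. It yields the diagonal matrices just found and the vectors $\lambda(u_a)=(w_{ia})_i$. The universal polynomials in the proof of Lemma~\ref{compress} now give (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Suppose $N_c=M_c$ for all $c$. By Proposition~\ref{exact}(2), the boundary complex of $B_{s+n}$ is exact in the middle. It is $P$-linear, so it remains exact after inverting $\Delta$. Hence the cocycle $(1\otimes\kappa)\gamma$ equals $\partial h$ for some $h\in B_{s+n}[\Delta^{-1}]$. By Lemma~\ref{special}, $\bar\gamma=\partial\theta(h)$ modulo weight greater than $d$, and $\theta(h)$ comes from $\bar Q_n^\ell$. Taking components of weight $d$ gives $\bar\gamma\in\partial\bar Q_n^\ell$, contrary to Proposition~\ref{class}.
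\end{proof}

\section{Passage to Projective Varieties}\label{global}

We now place copies of the local obstruction at distinct points, and add further simple points. The following lemma does the gluing. Two functions \emph{agree to order $d$} at a point if their Taylor polynomials of degree $d$ there are equal.

\begin{lemma}\label{glue}
Let a finite group $K$ act on an affine space, preserving a closed subset $Z$ and a finite set $\Lambda$. Let $y\in\Lambda$, and let $g$ be a $K_y$-invariant polynomial that vanishes on the components of $Z$ through $y$. For each $d$ there is a $K$-invariant polynomial that vanishes on $Z$, agrees with $g$ to order $d$ at $y$, and agrees with $0$ to order $d$ on $\Lambda\setminus Ky$.
\end{lemma}

\begin{proof}
Choose a polynomial $\chi$ that vanishes on the other components of $Z$, and agrees to order $d$ with $1$ at $y$ and with $0$ on $\Lambda\setminus\{y\}$. Sum the $K$-translates of $\chi g$ and divide by $|K_y|$.
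\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $r_0$ from Theorem~\ref{key}, and choose $\Phi\in N_{r_0}\setminus M_{r_0}$, homogeneous in degree and weight. By Proposition~\ref{exact}(1), there are $1\leq c\leq r_0$ and $m>c$, and a form $G\in(I_{c-1})_m$ with nonzero class in $M_c/P_+M_c$. We take $G$ homogeneous in weight too. Fix $r>r_0$ and a set $\Sigma=\{o_1,\dots,o_{r+1}\}$ of distinct points of $\A^3$. Let $d$ exceed both the weight of $\Phi$ and $r$ times the weight of $G$.

{\bf Step 1:} {\em An equation $G'\in I_r$.}
Put
$$q=\lfloor r/c\rfloor,\qquad h=r+1-qc\geq1,\qquad m'=qm+h\geq r+1+q>r+r/r_0 .$$
Let $y\in\Sigma^{m'}$ list each of $o_1,\dots,o_q$ exactly $m$ times and each of $o_{q+1},\dots,o_{q+h}$ once. Let $g$ be the product of $q$ copies of $G$, the $i$-th translated to $o_i$ and evaluated on the $i$-th block of $m$ points. If a tuple near $y$ has at most $r$ distinct entries, then some block has at most $c-1$, and so $g$ vanishes there. Apply Lemma~\ref{glue} with $K=S_{m'}$, $\Lambda=\Sigma^{m'}$, and $Z$ the set of tuples with at most $r$ distinct entries. We obtain $G'\in(I_r)_{m'}$.

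{\bf Step 2:} {\em A function $\Phi'\in N_r$.}
Write $\Phi=\Psi^\flat$ with $\Psi\in S^{r_0}R\otimes S^{m_0}R$, and put $h'=r-r_0\geq1$. Let $Z\subset(\A^3)^r\times(\A^3)^{m_0+h'}$ be the union of the subspaces $\{y_j=p_{\sigma(j)}\text{ for all }j\}$, taken over the maps $\sigma$ that are not surjective. By (\ref{flat}), $(\Psi')^\flat$ lies in $N_r$ exactly when $\Psi'$ vanishes on $Z$. Consider the point
$$(\underbrace{o_1,\dots,o_1}_{r_0},o_2,\dots,o_{h'+1}\,;\ \underbrace{o_1,\dots,o_1}_{m_0},o_2,\dots,o_{h'+1}).$$
For a component of $Z$ through it, $\sigma$ maps the first $m_0$ indices into, but not onto, the first $r_0$. As $\Phi\in N_{r_0}$, the translate of $\Psi$ to $o_1$ vanishes on that component. Lemma~\ref{glue}, with $K=S_r\times S_{m_0+h'}$ and $\Lambda=\Sigma^r\times\Sigma^{m_0+h'}$, gives $\Psi'$. Put $\Phi'=(\Psi')^\flat\in N_r$.

{\bf Step 3:} {\em Pulling back to $X$.}
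By Lemma~\ref{points}(2) there is $j_0\geq1$ with $(\Phi')^j\in A_r$ for all $j\geq j_0$. Choose $D\geq2r$ so that $G'\in P^D$ and the powers with $j_0\leq j<2j_0$ lie in the image of $P^D$. The same then holds for all $j\geq j_0$. Note that $D$ depends only on $r$.

Let $X,H,L$ be as in the theorem. Choose $0\neq s\in H^0(L\otimes H^{-D})$, and $s_0,\dots,s_3\in H^0(H)$ such that $\pi=(s_1/s_0,s_2/s_0,s_3/s_0)$ is a dominant map to $\A^3$. Let $U\subset X$ be a nonempty affine open set on which $s_0s$ does not vanish and $\pi$ is smooth. After composing $\pi$ with a translation, we may assume $\Sigma\subset\pi(U)$. Choose a holomorphic section $\iota$ of $\pi$ near $\Sigma$.

Trivializing $L$ on $U$ by $s_0^Ds$ gives $R_{\leq D}\subset H^0(L)\subset\O(U)$. Hence $P^D\subset S=\Sym H^0(L)$. Suppose a functional on $H^0(L)$ lies in the span of a subscheme $Z'$ of length at most $r$. The $(r,D-r)$ catalecticant of its restriction to $s\cdot\C[s_0,\dots,s_3]_D$ factors through $H^0(Z',H^r)$, so it has rank at most $r$. By Theorem~\ref{sets}, $G'$ vanishes on $Cac^{r-1}X$, and hence on $Sec^{r-1}X$.

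{\bf Step 4:} {\em Proof of (1).}
We evaluate forms in $S$ on linear combinations of $r+1$ points $\iota(p)$. Take $c$ variable points $p$ near each of $o_1,\dots,o_q$, with coefficients $t$. Take also the fixed points $o_{q+1},\dots,o_{q+h}$, with coefficients $z_1,\dots,z_h$. Taylor expansion in the variable points gives a homomorphism
$$\ex:S\longrightarrow A_c^{\otimes q}[z_1,\dots,z_h]\big/(\text{weight}>d).$$
By (\ref{flat}) and Step 1, $\ex(G')$ is a nonzero multiple of $G^{\otimes q}z_1\cdots z_h$.

Let $\mathfrak a\subset S$ be generated by the forms of degree less than $m'$ that vanish on $Sec^{r-1}X$. The expansion of such a form vanishes when any one of the $r+1$ coefficients is zero. It therefore lies in $z_1\cdots z_h\,M_c^{\otimes q}[z]$, and its coefficients have degree less than $qm$ in $t$. It follows that for every form in $\mathfrak a$, each coefficient of its expansion that has degree $qm$ in $t$ maps to zero in $(M_c/P_+M_c)^{\otimes q}$.

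On the other hand, the coefficient of $z_1^{j+1}z_2\cdots z_h$ in $\ex([1]^jG')$ is a nonzero multiple of $G^{\otimes q}$. Thus $[1]^jG'\notin\mathfrak a$ for every $j$, and $G'$ is not in the saturation of $\mathfrak a$. Since $G'$ vanishes on both varieties, and $\mathfrak a$ contains all equations of degree less than $m'$ of both, this proves (1).

{\bf Step 5:} {\em Proof of (2).}
The homogeneous coordinate ring of $Sec^{r-1}X$ is the image of $S$ in the domain $\O(U)^{\otimes r}[t]$. It contains $(\Phi')^j$ for all $j\geq j_0$. So $\Phi'/[1]^{m_0+h'}$ is a rational function on $Sec^{r-1}X$, all of whose high powers are regular on the affine chart $[1]\neq0$.

On a seminormal variety, a rational function whose square and cube are regular is regular. If $Sec^{r-1}X$ were seminormal, descending induction on the exponent would show that our function is regular on this chart. Then $[1]^j\Phi'$ would lie in the image of $S$ for some $j$.

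Expand as in Step 4, now with $r_0$ variable points near $o_1$ and the fixed points $o_2,\dots,o_{h'+1}$. Elements of $S$ have expansions in $A_{r_0}[z_1,\dots,z_{h'}]$, modulo weight greater than $d$. By Step 2, the expansion of $\Phi'$ is a nonzero multiple of $\Phi z_1\cdots z_{h'}$. The coefficient of $z_1^{j+1}z_2\cdots z_{h'}$ in the expansion of $[1]^j\Phi'$ then gives $\Phi\in A_{r_0}\cap N_{r_0}=M_{r_0}$. This contradicts the choice of $\Phi$.
\end{proof}

\end{document}
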